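\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Que}[equation]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}

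\title{Embedded minimal surfaces with prescribed area growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct connected, properly embedded minimal surfaces in $\RR^3$ whose area
grows arbitrarily fast. Every growth type allowed by the monotonicity formula
occurs, and any superlinear convex function of $R^2$ is the area in $B_R$ of such a
surface, up to an error $O(R^2)$.

The existence of embedded examples and the possibility of prescribing the growth
were both left open in \cite{CMM}.
\end{abstract}

\maketitle

\section{Introduction}

In 1835, Scherk found a singly periodic minimal surface that looks from far away
like two crossing planes. Like the plane and the catenoid, it has quadratic area
growth. The helicoid and the triply periodic surfaces have cubic growth. By
Meeks--Rosenberg \cite{MR}, cubic growth is the most that a connected, properly
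embedded minimal surface in $\RR^3$ can have if its curvature is bounded. By
Meeks--P\'erez--Ros \cite{MPR}, the curvature is bounded whenever the genus is
finite. Traizet \cite{T2} showed that in infinite genus it need not be.

Much faster growth is possible if one allows self-intersections or higher
codimension. Colding--Mart\'in--Minicozzi \cite{CMM} obtained exponential and
Gaussian lower bounds for holomorphic graphs in $\RR^4$ and for properly immersed
disks in $\RR^3$. Colding--Minicozzi \cite{CM2} then obtained arbitrarily fast growth
for holomorphic disks in cones in $\CC^2$, and for stationary varifolds that are
sums of catenoids with multiplicities. In contrast, sublinear height forces
Euclidean growth, \cite{CM1}. The first two questions at the end of \cite{CMM} ask
whether rapid growth is possible for an \emph{embedded} surface in $\RR^3$, and
whether the growth can be prescribed. Connectedness is the essential point in the
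first question, since a union of parallel planes can grow at any rate.

We answer both questions affirmatively. For every convex function $\Phi$ with
$\Phi(t)/t\to\infty$, we construct a connected, properly embedded minimal surface
$\Sigma\subset\RR^3$ with
\[
   \Area\,(B_R\cap\Sigma)=\Phi(R^2)+O(R^2)\qquad\text{as }R\to\infty .
\]
Thus the area can be asymptotic to $R^2\log R$, to $R^p$ for any $p>2$, to $\e^R$,
or to $\e^{\e^R}$, and it can exceed any given increasing function. It follows that
the monotonicity formula is the only restriction on the growth type of such a
surface. The precise statements are Theorem \ref{t:main} and Corollary
\ref{c:main}. We know of no earlier connected, properly embedded minimal surface in
$\RR^3$ that has been shown to grow faster than cubically.

The surfaces are obtained from infinitely many almost parallel planes by replacing
each line of intersection with a small Scherk surface. This way of removing
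intersections is due to Traizet \cite{T1}, for finitely many planes, and to
Kapouleas \cite{K1}, for coaxial catenoids and planes. The idea of desingularizing
infinitely many surfaces appears as a heuristic in \cite{T2}. In our setting the
periods of the Scherk surfaces tend to zero, and the curves of intersection are bent
by amounts that may be much larger than these periods. We therefore need a gluing
theorem in which no symmetry carries one handle to the next, and in which the period
adjusts itself along the curve. Kapouleas has announced a general theorem of this
kind; see \cite{K2}. We do not rely on it. Section \ref{s:glue} gives a direct proof
of the nearly straight case that we need, and Section \ref{s:global} applies it to
all the intersections simultaneously.

\section{Desingularizing two intersecting graphs}\label{s:glue}

We use coordinates $(x,y,z)$ on $\RR^3$ and put $e_2=(0,1,0)$. Let $\tau$ be
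translation by $2\pi e_2$ and let $\iota$ be reflection in $\{y=0\}$. Functions on
the cylinder $\cC=\RR\times(\RR/2\pi\ZZ)$ are identified with functions of $(x,y)$
that are periodic in $y$, so their graphs lie in $\RR^3$. We write $\|\cdot\|_m$ for
the $C^{m,1/2}$ norm, and
\[
   \cM(u)=\dv\frac{\nabla u}{\sqrt{1+|\nabla u|^2}} .
\]

\subsection{The gluing theorem}

For $0<b\le1$ and $0<\delta\le b/4$, let $\cU(b,\delta)$ be the set of pairs
$u=(u_1,u_2)$ of functions on $\cC$, even in $y$, such that $u_1-bx$ and $u_2$ are
supported in $\{|x|\le1\}$ and have $\|\cdot\|_{11}$ norm at most $\delta$. The two
graphs cross along a single curve and need not be minimal. Set
$V_r=\{|u_1-u_2|<r\}$.

\begin{Thm}\label{t:glue}
There are $\delta\le b/4$ and $C\ge1/b$, depending only on $b$, with the following
property. For each $u\in\cU(b,\delta)$ and each odd $N\ge C$, there is a connected,
properly embedded $C^2$ surface $T_N(u)\subset\RR^3$, invariant under $\tau$ and
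$\iota$, such that:
\begin{enumerate}
\item[(T1)] Each point of $T_N(u)$ over $(x,y)$ is within vertical distance
$C(1+|x|)/N$ of one of the two graphs. The mean curvature there is at most
$\max_i|\cM(u_i)(x,y)|$ in absolute value.
\item[(T2)] Over the complement of $V_{C/N}$, the surface consists of the graphs of
two functions $\tilde u_1,\tilde u_2$ with
\[
  \cM(\tilde u_i)=\cM(u_i),\qquad |\tilde u_i-u_i|\le C(1+|x|)/N,\qquad
  |\nabla\tilde u_i|\le C .
\]
For fixed $N$, uniform convergence of $u$ in $\cU(b,\delta)$ implies locally uniform
convergence of the $\tilde u_i$.
\item[(T3)] For $0<r\le1$, the part of $T_N(u)/\tau$ over $V_r$ has area at most
$C(r+1/N)$.
\end{enumerate}
\end{Thm}

It is important that $\delta$ does not depend on $N$. In the proof we dilate by $N$,
so that the surface is a slowly varying deformation of $N$ periods of a fixed Scherk
surface. We build it from exact solutions, which leaves an error of order $1/N$. The
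linearized equation separates into $N$ Floquet modes. One direction, which slides
the handles along the curve, degenerates at low frequency. We control it by treating
the parametrization of the curve as an unknown.

Throughout this section, constants depend only on $b$.

\subsection{Scherk's surface and its Jacobi fields}

Let $P_1=\{z=bx\}$ and $P_2=\{z=0\}$. Choose orthonormal coordinates $(x',z')$ in
the $(x,z)$-plane in which these planes are $z'=\pm(\sigma/c)x'$, where $0<\sigma<c$
and $\sigma^2+c^2=1$. Scherk's minimal surface and its unit normal, in the
coordinates $(x',y,z')$, are
\begin{gather*}
  S=\{\sigma^2\cosh(z'/\sigma)-c^2\cosh(x'/c)=\cos y\},\\
  \nu=\frac{(-c\sinh(x'/c),\ \sin y,\ \sigma\sinh(z'/\sigma))}
           {c\,\sigma\,(\cosh(x'/c)+\cosh(z'/\sigma))} .
\end{gather*}
Let $X_0:S\to\RR^3$ be the inclusion. We recall some classical facts; see \cite{Ka}.
The surface is connected, embedded, and invariant under $\tau$ and $\iota$. The
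Gauss map is a conformal diffeomorphism from $S/\tau$ onto the sphere minus four
points of the equator $\{\nu\cdot e_2=0\}$. It takes each piece
$\{j\pi<y<(j+1)\pi\}$ onto an open hemisphere.

Away from the $y$-axis, $S$ consists of four \emph{wings}. Each is a graph over a
half-plane $\{s>s_0\}$ in $P_1$ or $P_2$, where $s$ is the distance to the axis. The
graph function is a constant plus $O(\e^{-s})$, with all derivatives. We fix $s_0$
large, use $(s,y)$ as coordinates on each wing, and let $X_0^\flat$ be the
orthogonal projection of the wing to its plane. Extend $s$ to a smooth function
$s\ge1$ on $S$ that is invariant under $\tau$ and $\iota$ and is at most $s_0$ off
the wings. Fix a cutoff $\chi(s)$, supported in the wings, with $0\le\chi\le1$ and
$\chi=1$ for $s\ge s_0+1$.

Let $L=\Delta+|II|^2$ be the Jacobi operator of $S$. On the wings, its coefficients
differ from those of $\Delta_0=\partial_s^2+\partial_y^2$ by $O(\e^{-s})$. Define
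\[
  Z=e_2\cdot\nu,\qquad Y=(x,0,z)\cdot\nu,\qquad
  q=|\nabla y|^2Z+2\nabla y\cdot\nabla Y .
\]
Here $Y$ is bounded and even in $y$, while $Z$ and $q$ are odd and $O(s\,\e^{-s})$.
The functions $Z$ and $yZ+Y$ are the Jacobi fields of translation along the axis and
of dilation. Since $\Delta y=0$, it follows that $LY=-2\nabla y\cdot\nabla Z$ and,
for any function $a(y)$,
\begin{equation}\label{e:phase}
   L(aZ+a'Y)=a''q+a'''|\nabla y|^2Y .
\end{equation}

A function $u$ is \emph{$\kappa$-Floquet} if $u\circ\tau=\e^{2\pi i\kappa}u$. For
$0<\gamma<1$, let $\cE_\gamma$ be the space of $\tau$-invariant functions in
$\e^{-\gamma s}C^{0,1/2}$. Let $\cD_\gamma$ be the space of $\tau$-invariant
$C^{2,1/2}$ functions that are, on each wing, a constant plus an element of
$\e^{-\gamma s}C^{2,1/2}$. The use of the Gauss map in the next lemma follows
Montiel--Ros \cite{MoR}; see also \cite{W} for the index and nullity of related
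surfaces.

\begin{Lem}\label{l:jacobi}
\begin{enumerate}
\item[(i)] A bounded $\kappa$-Floquet solution of $Lu=0$ equals $a\cdot\nu$ for some
$a\in\CC^3$. In particular, it vanishes if $\kappa\in\RR\setminus\ZZ$.
\item[(ii)] The range of $L:\cD_\gamma\to\cE_\gamma$ consists of all $G$ with
$\int_{S/\tau}G\,\nu=0$.
\item[(iii)] $\int_{S/\tau}Z\,q<0$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Multiply the equation by $\bar u$ and the square of a cutoff in $s$, and
integrate over one period. Since the wings have linear area growth modulo $\tau$,
this shows that $u$ has finite energy and that
$\int(|\nabla u|^2-|II|^2|u|^2)=0$. Under the Gauss map, this integral is the sum
over two hemispheres of
\[
   Q(u)=\int(|\nabla u|^2-2|u|^2),
\]
and $\Delta u+2u=0$ on each of them. On one hemisphere, the average $u_0$ of $u$
over rotations about the pole is a regular rotationally symmetric solution. Hence it
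is a multiple of $Z$, and $Q(u_0)=0$. Therefore $Q(u)=Q(u-u_0)$. The function
$u-u_0$ has mean zero, and the first nonzero Neumann eigenvalue of the hemisphere is
$2$, with linear eigenfunctions. So $Q(u)\ge0$, with equality only if $u$ is linear.
Equality must hold on both hemispheres, and unique continuation gives
$u=a\cdot\nu$.

(ii) The condition is necessary by Green's formula. On the sphere, the equation
$Lw=G$ reads $\Delta w+2w=2G/|II|^2$. The distance to a puncture is comparable to
$\e^{-s}$, so the right side is in $L^p$ for some $p>1$. If the condition holds, the
Fredholm alternative gives a continuous solution. On a wing, $w$ is bounded and
$\Delta_0w=O(\e^{-\gamma s})$. Separation of variables and Schauder estimates give
$w\in\cD_\gamma$.

(iii) By \eqref{e:phase}, $q=L(\frac12y^2Z+yY)$. Apply Green's formula on
$\{0<y<2\pi\}$. On the boundary, $Z$ vanishes and the conormal is $\pm e_2$. Thus
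\[
   \int_{S/\tau}Z\,q=-2\pi\int_{S\cap\{y=0\}}Y\,\partial_yZ .
\]
The formula for $\nu$ gives $\partial_yZ>0$ on $\{y=0\}$. Put $t_1=|z'|/\sigma$ and
$t_2=|x'|/c$. On $\{y=0\}$ we have $\sigma^2\cosh t_1>c^2\cosh t_2$, and so
$t_1>t_2$. The function $Y$ has the sign of
\[
  (\sigma^2\cosh t_1)\,t_1\tanh t_1-(c^2\cosh t_2)\,t_2\tanh t_2>0 . \qedhere
\]
\end{proof}

\subsection{A family of exact solutions}

Let $\omega$ be an $\RR^3$-valued one-form on $S$ of rank two, and let $n(\omega)$
be the oriented unit normal of its image. Put $\beta(\omega)=\omega\times n(\omega)$,
and let $\fa(\omega)$ be $n(\omega)$ times the area form induced by $\omega$. An
immersion $X$ with mean curvature $H_X$ satisfies
\[
   d\beta(dX)=H_X\,\fa(dX).
\]
The normalization is such that $H_X=\cM(u)$ for a graph with its upward normal. Both
$\beta$ and $\fa$ extend holomorphically to complex $\omega$ near $dX_0$. If $*$ is
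the Hodge star of $S$, then the derivative of $\nu\cdot*d\beta(dX)$ at $X_0$ in the
direction $\xi$ is $L(\nu\cdot\xi)$.

The next lemma says that a linear image of $S$ can be made minimal by a bounded
correction.

\begin{Lem}\label{l:family}
There is a holomorphic map $A\mapsto w_A\in\cD_{1/2}$, defined for complex $3\times3$
matrices near $I$, such that $w_I=0$ and
\[
   \omega_A=A\,dX_0+d(w_A\nu)\qquad\text{satisfies}\qquad d\beta(\omega_A)=0 .
\]
It is real for real $A$, and $w_{\iota A\iota}=w_A\circ\iota$. Its derivative at $I$
in the direction $e_2\otimes e_2$ is $Y$.
\end{Lem}

\begin{proof}
Fix a smooth nonzero $\eta\ge0$ with compact support in $S/\tau$ that is even in
each of $x',y,z'$. Consider the following equations for
$(w,a)\in\cD_{1/2}\times\CC^3$:
\[
  \nu\cdot*d\beta\big(A\,dX_0+d(w\nu)\big)=\eta\,a\cdot\nu,\qquad
  \int_{S/\tau}\eta\,w\,\nu=0 .
\]
The matrix $\int\eta\,\nu\otimes\nu$ is positive definite. By Lemma \ref{l:jacobi},
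the linearization at $(A,w,a)=(I,0,0)$ is an isomorphism onto
$\cE_{1/2}\times\CC^3$. The implicit function theorem gives a holomorphic solution,
and uniqueness gives the reality and the symmetry.

Let $A$ be real. By Stokes' theorem, $\int_{S/\tau}d\beta(\omega_A)$ is the sum of
the fluxes of the four wings. Opposite wings are asymptotic to opposite parallel
half-planes, so their fluxes cancel. Since $d\beta(\omega_A)$ is parallel to
$n=n(\omega_A)$, we get
\[
   \int_{S/\tau}\eta\,(a\cdot\nu)\,\frac{n}{\nu\cdot n}=0 .
\]
For $A$ near $I$, this forces $a=0$. By holomorphy, $a=0$ also for complex $A$.

Finally, the derivative $\dot w$ in the direction $e_2\otimes e_2$ satisfies
$L(yZ+\dot w)=0$. Thus $\dot w-Y$ is a bounded periodic Jacobi field. It vanishes
because $\int\eta\,\dot w\,\nu=0$ and, by parity, $\int\eta\,Y\nu=0$.
\end{proof}

\subsection{The linear problem}

We start with the flat cylinder.

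\begin{Lem}\label{l:flat}
Let $|\kappa|\le\frac12$ and $m\ge0$. Let the vector field $F$ and the function $G$
be $\kappa$-Floquet on the $(s,y)$-plane. Then $\Delta_0v=\dv F+G$ has a
$\kappa$-Floquet solution on $\{s\ge0\}$, linear in $(F,G)$, with
\[
  \|\nabla v\|_{m+1}+\sup\frac{|v|}{1+|s|}\le
  C_m\Big(\|F\|_{m+1}+\|G\|_m+\int\sup_y|G|\,ds\Big).
\]
For $\kappa=0$, this holds on the whole plane, and $v$ has mean zero on $\{s=0\}$.
\end{Lem}

\begin{proof}
Separate the Fourier mode $\e^{i\kappa y}$ from the others. The other modes have
frequency at least $\frac12$ in absolute value. On them the Green's function decays
exponentially, uniformly in $\kappa$, and Schauder estimates bound the solution in
$C^{m+2,1/2}$.

The coefficient of $\e^{i\kappa y}$ must solve
$v''-\kappa^2v=F_1'+i\kappa F_2+G$, where $F_1,F_2,G$ now denote the corresponding
coefficients of the data. If $\kappa=0$, take $v(0)=0$ and $v'=F_1+\int_0^sG$.
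Otherwise, convolve the right side with $E=-\e^{-|\kappa||s|}/(2|\kappa|)$. The
functions $\kappa E$ and $E'$ are uniformly bounded, and the measures $\kappa^2E$,
$\kappa E'$, $E''$ have uniformly bounded mass. Hence
\[
   |\kappa v|+|v'|\le C(\|F\|_{L^\infty}+\|G\|_{L^1}).
\]
Subtracting $v(0)\,\e^{-|\kappa|s}$ preserves this bound on $\{s\ge0\}$ and makes
$v(0)=0$. The higher derivatives are bounded by the equation.
\end{proof}

Fix an odd $N$. A $\tau^N$-invariant tensor field $F$ on $S$, or on the wings, is
uniquely a sum $\sum_{|k|<N/2}F_k$, where $F_k$ is $(k/N)$-Floquet. Let $\cA^m$ be
the space with norm
\[
   \|F\|_{\cA^m}=\sum_{|k|<N/2}\|F_k\|_m .
\]
Products are bounded in this norm, uniformly in $N$. Consequently, convergent power
series with $\tau$-invariant coefficients define bounded holomorphic maps on small
balls of $\cA^m$, uniformly in $N$. Write $\partial_\tau F=F\circ\tau-F$. Each $F_k$
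is an average of translates of $F$ with unimodular coefficients, and
$(\partial_\tau^2F)_k=(\e^{2\pi ik/N}-1)^2F_k$. Therefore
\begin{equation}\label{e:crit}
   \|F\|_{\cA^m}\le C\big(\|F\|_m+N^2\|\partial_\tau^2F\|_m\big).
\end{equation}

Put $\varrho=\e^{-s/2}+N^{-1}\e^{-s/N}$. Let $\cY$ be the space of pairs $f=(F,G)$,
consisting of a tangent vector field and a function, with norm
$\|F\|_{\cA^1}+\|G/\varrho\|_{\cA^0}$. In equations, $f$ stands for the function
$\dv F+G$. Let $\cX$ be the space of $\tau^N$-invariant maps $\xi:S\to\CC^3$ with
norm
\[
   \|\xi\|_\cX=\|d\xi\|_{\cA^1}+\|\xi/(N+s)\|_{\cA^1}.
\]
Call $(\varphi,\xi)$ \emph{admissible} if
$\varphi(t)=\sum_{0<|k|<N/2}\varphi_k\e^{ikt}$ is real and odd, and $\xi\in\cX$ is
real with $\xi\circ\iota=\iota\xi$. Set
\begin{gather*}
  \|(\varphi,\xi)\|=\sum k^2|\varphi_k|+\|\xi\|_\cX,\\
  \Lambda(\varphi,\xi)=L(\nu\cdot\xi)+\varphi''(y/N)\,q
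       +N^{-1}\varphi'''(y/N)\,|\nabla y|^2Y .
\end{gather*}

\begin{Pro}\label{p:linear}
Suppose that $f\in\cY$ is, as a function, real and even in $y$. Then
$\Lambda(\varphi,\xi)=f$ has an admissible solution, linear in $f$, with
$\|(\varphi,\xi)\|\le C\|f\|_\cY$. The constant does not depend on $N$.
\end{Pro}

\begin{proof}
Taking real parts and averaging over $\iota$ turns any solution into an admissible
one, so we may work one mode at a time. Put $\kappa=k/N$ and
\[
   \Pi_\kappa=\e^{i\kappa y}\big(q+i\kappa|\nabla y|^2Y\big).
\]
For $f=f_k$ of norm one, we must solve $L(\nu\cdot\xi)+\mu\,\Pi_\kappa=f$ with
$|\mu|+\|\xi\|_\cX\le C$, and with $\mu=0$ if $k=0$. For $k\ne0$ we then take
$\varphi_k=-\mu/k^2$.

\emph{Reduction to a decaying right side.} On each wing, apply Lemma \ref{l:flat} to
$(\chi F,\chi G)$, noting that $\int\varrho\,ds\le3$. The solution $v$ grows at most
linearly, while $d\nu$ and $L-\Delta_0$ are $O(\e^{-s})$. So $\chi v\nu$ is bounded
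in $\cX$, and $f-L(\chi v)$ is bounded in $\e^{-s/2}C^{0,1/2}$. We may therefore
assume that $f$ is bounded in the latter space. For $k=0$, evenness gives
$\int_{S/\tau}Zf=0$, and the reduction preserves this by Green's formula.

\emph{The mode $\kappa=0$.} Let $a\in\CC^3$ have no $y$-component, and let $\nu_j$
be the limiting normals of the wings. Green's formula gives
\begin{equation}\label{e:flux}
   \int_{S/\tau}\nu\,L(s\,a\cdot\nu)=2\pi\sum_{j=1}^4(a\cdot\nu_j)\,\nu_j .
\end{equation}
The $\nu_j$ span the $(x,z)$-plane, so the right side is an isomorphism of that
plane. By Lemma \ref{l:jacobi}(ii), we can solve $f=Lw+L(s\,a\cdot\nu)$ with
$w\in\cD_{1/2}$. Take $\xi=w\nu+s\,a$.

\emph{Small $\kappa\ne0$.} Let $\pm$ be the sign of $\kappa$, and put $p=\pm iy-s$
and $g=\e^{|\kappa|p}$. Then
\begin{gather*}
  g^{-1}L(gw)=Lw+|\kappa|\,Jw+\kappa^2(\nabla p\cdot\nabla p)\,w,\\
  Jw=L(pw)-p\,Lw=2\nabla p\cdot\nabla w+w\,\Delta p .
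\end{gather*}
Both $\Delta p$ and the bilinear product $\nabla p\cdot\nabla p$ are $O(\e^{-s})$.
Thus $J$ and multiplication by $\nabla p\cdot\nabla p$ are bounded from $\cD_{1/4}$
to $\cE_{1/4}$. Define $v_\kappa=(\e^{i\kappa y}-g)\,Y/(i\kappa)$. For
$|\kappa|\le\frac14$, for $w\in\cD_{1/4}$, and for $a$ as above, we claim that
\begin{align*}
  g^{-1}L(gw)&=Lw+O(\kappa),\\
  g^{-1}L\big(-g\,a\cdot\nu/|\kappa|\big)
     &=L(s\,a\cdot\nu)\mp iL\big((a\cdot X_0)Z\big)+O(\kappa),\\
  g^{-1}(\Pi_\kappa-Lv_\kappa)&=q\pm iL(sY)+O(\kappa),
\end{align*}
with errors measured in the operator norm into $\cE_{1/4}$. The first formula is
clear. The left side of the second is $-L(p\,a\cdot\nu)+O(\kappa)$, and
$y\,a\cdot\nu-(a\cdot X_0)Z$ is the Jacobi field of a rotation. The left side of the
third is exactly
\[
  \e^{|\kappa|s}|\nabla y|^2Z+\frac{1-\e^{|\kappa|s}}{i\kappa}\,LY
   \mp iJY-i\kappa(\nabla p\cdot\nabla p)\,Y .
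\]
Since $Z$ and $LY$ are $O(\e^{-s})$, this is
$|\nabla y|^2Z\pm is\,LY\mp iJY+O(\kappa)$. The definition of $J$ now gives the
claim.

Without the errors, the right sides define the operator
\[
  (w,a,\mu)\mapsto L\big(w\mp i(a\cdot X_0)Z\big)+L(s\,a\cdot\nu)
        +\mu\big(q\pm iL(sY)\big).
\]
It maps onto $\cE_{1/4}$. Indeed, every term except $\mu q$ is orthogonal to $Z$. By
Lemma \ref{l:jacobi}(iii), we can choose $\mu$ to match the integral against $Z$. By
\eqref{e:flux}, we can then choose $a$ to match the integrals against the other two
components of $\nu$. Lemma \ref{l:jacobi}(ii) then gives $w$, since
$(a\cdot X_0)Z\in\cD_{1/4}$.

Hence there is $\kappa_0\le\frac14$ such that the operator with the errors included
has a uniformly bounded right inverse for $0<|\kappa|\le\kappa_0$. Apply it to
$g^{-1}f$, which is bounded in $\cE_{1/4}$, and set
\[
   \xi=g\,w\,\nu-\frac{g}{|\kappa|}\,a-\mu\,v_\kappa\,\nu .
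\]
This solves the equation. The derivatives of $g/|\kappa|$ and of $v_\kappa$ are
bounded, $|v_\kappa|\le Cs$, and $1/|\kappa|\le N$. Thus $\|\xi\|_\cX\le C$.

\emph{The range $\kappa_0\le|\kappa|\le\frac12$.} On $\kappa$-Floquet functions that
are square integrable over a period, $-L$ is self-adjoint with essential spectrum
$[\kappa^2,\infty)$. It has no kernel by Lemma \ref{l:jacobi}(i), so it is
invertible. The operators $\e^{-i\kappa y}L\,\e^{i\kappa y}$ depend continuously on
$\kappa$, so the inverses are uniformly bounded. Local estimates give
$\|L^{-1}f\|_2\le C$. Take $\mu=0$ and $\xi=(L^{-1}f)\,\nu$.
\end{proof}

\subsection{The nonlinear estimate}

Let $\cW$ be the space of functions $\psi(x,t,z)=\sum_n\psi_n(x,z)\,\e^{int}$ with
norm
\[
   \|\psi\|_\cW=\sum_{n\in\ZZ}(1+n^2)(1+|n|/N)^2\,\|\psi_n\|_{C^4(\RR^2)} .
\]
Products are bounded in $\cW$, uniformly in $N$. For small $\CC^3$-valued
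$\psi\in\cW$ and small $\xi\in\cX$, put $A(t)=I+D\psi(0,t,0)$ and define
\begin{align*}
  X&=X_0+N\psi(X_0/N)+w_{A(y/N)}\,\nu+\xi/N &&\text{on }S,\\
  X^\flat&=X_0^\flat+N\psi(X_0^\flat/N)&&\text{on the wings},\\
  \cF(\psi,\xi)&=N\,\nu\cdot*\big[d\beta(dX)-\chi\,d\beta(dX^\flat)\big].
\end{align*}

\begin{Lem}\label{l:nonlinear}
The function $\cF$ is represented by a holomorphic map from a ball about $0$ in
$\cW\times\cX$ to $\cY$ that vanishes at $0$. The radius of the ball and a bound for
the map are independent of $N$. As functions,
$D\cF(0)(\varphi\,e_2,\xi)=\Lambda(\varphi,\xi)$.
\end{Lem}

\begin{proof}
For a weight $\varpi(s)$, we write $F=O(\varpi)$ if $F/\varpi$ is a holomorphic
function of $(\psi,\xi)$ with values in $\cA^1$, bounded on a fixed ball uniformly
in $N$. By the choice of norm, $\psi$, $D\psi$ and $D^2\psi$ are $O(1)$ when
evaluated at $X_0/N$, at $X_0^\flat/N$, at $(0,y/N,0)$, or at a fixed convex
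combination of these points.

Put $\omega=dX$ and $\omega^\flat=dX^\flat$. Let $\omega_\circ$ and
$\omega_\circ^\flat$ be the forms obtained by substituting $A=A(y/N)$ into
$\omega_A$ and $A\,dX_0^\flat$. Then
\begin{align*}
  \omega-\omega_\circ&=\big(D\psi(X_0/N)-D\psi(0,y/N,0)\big)\,dX_0\\
     &\qquad+N^{-1}\big(\partial_tw_{A(t)}\big)\big|_{t=y/N}\,\nu\,dy+N^{-1}d\xi,\\
  \omega^\flat-\omega_\circ^\flat
     &=\big(D\psi(X_0^\flat/N)-D\psi(0,y/N,0)\big)\,dX_0^\flat .
\end{align*}
We have $X_0-X_0^\flat=O(1)$ and $dX_0-dX_0^\flat=O(\e^{-s})$. The fundamental
theorem of calculus and Lemma \ref{l:family} therefore give
\begin{equation}\label{e:forms}
\begin{gathered}
  \omega-\omega_\circ=O(s/N),\qquad
  \omega^\flat-\omega_\circ^\flat=O(s/N),\qquad
  \omega_\circ-\omega_\circ^\flat=O(\e^{-s/2}),\\
  (\omega-\omega^\flat)-(\omega_\circ-\omega_\circ^\flat)=O(1/N),\qquad
  X-X^\flat=O(1+s/N).
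\end{gathered}
\end{equation}
If the ball is small and $s_0$ is large, all four forms are close to $dX_0$ in
$\cA^1$. We claim that
\[
  B=\beta(\omega)-\beta(\omega_\circ)
     -\chi\big[\beta(\omega^\flat)-\beta(\omega_\circ^\flat)\big]=O(1/N).
\]
Where $s$ is bounded, this follows from the first two estimates in \eqref{e:forms}.
Where $\chi=1$, let $\beta'$ and $\beta'_\circ$ be the averages of $D\beta$ over the
segments $[\omega^\flat,\omega]$ and $[\omega_\circ^\flat,\omega_\circ]$. Then
$\beta'-\beta'_\circ=O(s/N)$, and
\[
  B=\beta'\big[(\omega-\omega^\flat)-(\omega_\circ-\omega_\circ^\flat)\big]
     +(\beta'-\beta_\circ')(\omega_\circ-\omega_\circ^\flat)=O(1/N).
\]

For constant $A$, both $\beta(\omega_A)$ and $\beta(A\,dX_0^\flat)$ are closed. It
follows that
\begin{align*}
  d\beta(\omega)-\chi\,d\beta(\omega^\flat)
   &=dB+d\chi\wedge\big[\beta(\omega^\flat)-\beta(\omega_\circ^\flat)\big]\\
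   &\quad+N^{-1}dy\wedge\partial_t
      \big[\beta(\omega_{A(t)})-\chi\,\beta(A(t)\,dX_0^\flat)\big]\big|_{t=y/N}.
\end{align*}
The last two terms are $O(\e^{-s/2}/N)$. Moreover,
$\nu\cdot dB=d(\nu\cdot B)-d\nu\wedge B$, and $d\nu=O(\e^{-s})$. This writes $\cF$
as $\dv F+G$, with $F=O(1)$ and $G=O(\e^{-s/2})$ both vanishing at $(0,0)$.

If $\psi=\varphi(t)\,e_2$, then $X^\flat$ is planar, so $d\beta(dX^\flat)=0$. By
Lemma \ref{l:family}, the normal part of the first variation of $X$ is
\[
   N\varphi(y/N)\,Z+\varphi'(y/N)\,Y+\nu\cdot\xi/N .
\]
The last assertion now follows from \eqref{e:phase}.
\end{proof}

\subsection{Proof of the gluing theorem}

\emph{Step 1: straightening the graphs.} Let $x=\gamma(t)$ be the curve on which
$u_1(x,t)=u_2(x,t)$. Put
\[
  v_1(x,t)=u_1(x+\gamma(t),t)-bx,\qquad v_2(x,t)=u_2(x+\gamma(t),t),
\]
so that $v_1(0,t)=v_2(0,t)$. Define
\[
  \psi_0(x,t,z)=\big(\gamma(t),\ 0,\ v_1(z/b,t)+v_2(x-z/b,t)-v_1(0,t)\big).
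\]
The map $\mathrm{id}+\psi_0$ commutes with $\iota$ and takes $P_i$ onto the graph of
$u_i$. We have $\|\psi_0\|_{C^{11}}\le C\delta$. By interpolation, $\psi_0$ depends
continuously on $u\in\cU(b,\delta)$ in the $C^{10}$ norm.

Let $(\varphi,\xi)$ be admissible with norm at most $\rho\le\frac12$. For a function
$g$ that is periodic in $t$, write $g_\varphi(x,t,z)=g(x,t+\varphi(t),z)$. We claim
that
\begin{equation}\label{e:comp}
  \|g_\varphi\|_\cW\le C\|g\|_{C^{10}},\qquad
  \|g_\varphi-g_{\tilde\varphi}\|_\cW\le
       C\|g\|_{C^{11}}\sum k^2|\varphi_k-\tilde\varphi_k| .
\end{equation}
Since $|\varphi'|\le1$ and $|\varphi^{(j)}|\le N^{j-2}$ for $j\ge2$, the $n$-th
Fourier coefficient of $g_\varphi$, for $n\ne0$, has $C^4$ norm at most
$C\|g\|_{C^8}\min(n^{-2},N^2n^{-4})$. So $g_\varphi$ is bounded by $C\|g\|_{C^8}$ in
the algebra defined like $\cW$ but without the factor $1+n^2$. The functions
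$\varphi'$ and $\varphi''$ are also bounded in that algebra. The identity
\[
  \partial_t^2g_\varphi=(g_{tt})_\varphi\,(1+\varphi')^2+(g_t)_\varphi\,\varphi''
\]
gives the first bound in \eqref{e:comp}. The second follows by integrating
$(\varphi-\tilde\varphi)\,g_t$ along the segment from $\tilde\varphi$ to $\varphi$.

We use $X$ and $X^\flat$ with
\[
   \psi=\varphi\,e_2+(\psi_0)_\varphi .
\]
The map $\mathrm{id}+\psi$ still takes $P_i$ onto the graph of $u_i$. Also, $X$ is
real and $X\circ\iota=\iota X$.

\emph{Step 2: the equation.} On a wing over $P_i$, let $H=\pm\cM(u_i)$, with the
plus sign if $\nu$ points upward. We regard $H$ as a function on $\RR^3$ that is
independent of $z$. We will solve
\begin{equation}\label{e:H}
   H_X=N^{-1}\chi\,H(X/N).
\end{equation}
Since $X^\flat/N$ parametrizes part of the graph of $u_i$, we have
$d\beta(\omega^\flat)=N^{-1}H(X^\flat/N)\,\fa(\omega^\flat)$. So \eqref{e:H} is
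equivalent to $\cF(\psi,\xi)+\cG=0$, where
\[
  \cG=\chi\,\nu\cdot*\big[H(X^\flat/N)\,\fa(\omega^\flat)-H(X/N)\,\fa(\omega)\big].
\]
We claim that $(0,\cG)$ has norm at most $C\delta$ in $\cY$, and Lipschitz constant
at most $C\delta$ as a function of $(\varphi,\xi)$. Put
$X_\theta=(1-\theta)X^\flat+\theta X$. The bracket is minus
\[
  \int_0^1\Big[N^{-1}DH(X_\theta/N)(X-X^\flat)\,\fa(dX_\theta)
     +H(X_\theta/N)\,D\fa(dX_\theta)(\omega-\omega^\flat)\Big]\,d\theta .
\]
As $H$ is supported in $\{|x|\le1\}$, the integrand vanishes for $s\ge CN$. For
$s\le CN$, the estimates \eqref{e:forms} show that $N^{-1}(X-X^\flat)$ and
$\omega-\omega^\flat$ are $O(\varrho)$. These factors and those involving $\fa$ are
bounded holomorphic functions of $(\psi,\xi)$, so they are Lipschitz on a smaller
ball.

It remains to treat the compositions. The formulas for $X$ and $X^\flat$ give
$|dX_\theta|\le C$ and $|\partial_\tau dX_\theta|\le C/N$. Integrating in $y$ gives
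$|\partial_\tau X_\theta|\le C$ and $|\partial_\tau^2X_\theta|\le C/N$. By the chain
rule, any periodic $g$ satisfies
$\|\partial_\tau^2\,g(X_\theta/N)\|_{C^1}\le CN^{-2}\|g\|_{C^3}$. Thus
\eqref{e:crit} gives
\[
   \|g(X_\theta/N)\|_{\cA^0}\le C\|g\|_{C^3}.
\]
The same holds for convex combinations of the maps $X_\theta$ belonging to two
values of $(\varphi,\xi)$. On $\{s\le CN\}$, the map $X_\theta/N$ depends on
$(\varphi,\xi)$ in a Lipschitz way in $\cA^0$. Taking $g=H$, $DH$ and $D^2H$, and
using $\|H\|_{C^5}\le C\delta$, proves the claim. The same estimates show that $\cG$
is continuous in $u$.

By Lemma \ref{l:nonlinear}, the equation is
\[
  \Lambda(\varphi,\xi)=-D\cF(0)\big((\psi_0)_\varphi,0\big)
     -\big[\cF-D\cF(0)\big](\psi,\xi)-\cG .
\]
The right side is real and even in $y$. By the Cauchy estimates and \eqref{e:comp},
its norm in $\cY$ is at most $C(\delta+\rho^2)$ and its Lipschitz constant is at
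most $C(\delta+\rho)$. Choose $\rho$ small and then $\delta$ small, independently of
$N$. Proposition \ref{p:linear} and the contraction principle give an admissible
solution, which depends continuously on $u$.

\emph{Step 3: the surface.} Set $T_N(u)=X(S)/N$. It is invariant under $\tau$ and
$\iota$. The surface $S$ is connected, periodic and embedded, and its wings diverge
at positive angles. Hence its intrinsic and extrinsic distances are comparable.
Since $|dX-dX_0|\le C(\rho+\delta)$, the map $X$ is a bi-Lipschitz embedding when
$\rho$ and $\delta$ are small. In particular, it is proper.

The part $\{s\le s_0+1\}$ is mapped within $C/N$ of the curve of intersection of the
graphs. On each remaining wing, $dX$ is close to $dX_0^\flat$. So its image is a
graph with bounded gradient over a half-cylinder whose boundary lies in $V_{C/N}$.
By \eqref{e:forms}, this graph is within $C(1+|x|)/N$ of the corresponding half of
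the graph of $u_i$. Together with \eqref{e:H}, this gives (T1) and (T2). Points over
$V_r$ have $s\le C(rN+1)$, and that part of $S/\tau^N$ has area at most $CN(rN+1)$.
Dividing by $N^2$ gives (T3). \qed

\section{Embedded minimal surfaces in $\RR^3$ with prescribed area growth}
\label{s:global}

Throughout this section, we fix $0<\varepsilon<1$ and a sequence
\[
   0<h_1<h_2<\cdots,\qquad h_j\to\infty .
\]
We construct a connected surface with nearly the same area in balls as the union of
the planes $\{z=h_j\}$.

\subsection{Overview of the construction}

We first tilt the $j$-th plane to $z=h_j+b_jx$. The slopes decrease so fast that the
areas hardly change, any two planes cross, and no three come close to a common
point. These properties survive when the planes are replaced by nearby graphs $u_j$,
even though the graphs may drift linearly away from the planes.

At each crossing, we insert the surface of Theorem \ref{t:glue} and join it to the
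two graphs with a cutoff. This creates an error in the mean curvature, which is as
small as we like if the number of handles is large. Finally, we use a fixed point
theorem to choose the graphs so that their own mean curvature cancels all of these
errors.

The size of the perturbation allowed in Theorem \ref{t:glue} depends neither on the
number of handles nor on the distance to the next crossing. For this reason, no
lower bound on the gaps $h_{j+1}-h_j$ is needed.

\subsection{Choice of slopes and parameters}

Let $c_0>0$ be a small absolute constant, and put
\[
   d_j=\min\{1,\ h_2-h_1,\ \dots,\ h_{j+1}-h_j\}.
\]
Once $b_j>0$ is chosen, let $\delta_j$ and $C_j$ be the constants of Theorem
\ref{t:glue} for $b=b_j$, and set $\varepsilon_j=c_0\delta_j$. Choose the slopes
inductively so that $b_j\le c_0\,\varepsilon\,2^{-j}$ and, for $j\ge2$,
\begin{equation}\label{e:slopes}
  b_j\le\varepsilon_{j-1},\qquad
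  8\,b_j\Big(\pi+\frac{2(h_j+2)}{b_{j-1}}\Big)\le d_j .
\end{equation}

Let $\cK$ be the set of sequences $v=(v_j)$ of functions on $\cC$, even in $y$, with
\[
   \int v_j(0,y)\,dy=0,\qquad \|\nabla v_j\|_{10}\le\varepsilon_j .
\]
This set is convex, and it is compact for locally uniform convergence of each $v_j$.
For $v\in\cK$, put $u_j=h_j+b_jx+v_j$. Then
\begin{equation}\label{e:sheets}
  |u_j-h_j|\le2b_j(|x|+\pi),\qquad
  \partial_x(u_j-u_k)\ge b_j/2\quad\text{for }j<k .
\end{equation}
For $j<k$, define
\begin{gather*}
  r_{jk}=r_{kj}=\min\Big\{\frac{d_k}{100},\ \frac{b_j}{100},\
        \frac{c_0\,\varepsilon\,2^{-j-k}}{C_j}\Big\},\\
  U_{jk}=U_{kj}=\{|u_j-u_k|<5r_{jk}\}.
\end{gather*}

\begin{Lem}\label{l:separate}
Let $v\in\cK$ and let $j,k,l$ be distinct. On $U_{jk}$, the function $u_l$ differs
from both $u_j$ and $u_k$ by at least $45\,r_{jk}$. In particular,
$U_{jk}\cap U_{jl}=\emptyset$.
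\end{Lem}

\begin{proof}
Consider three indices $i<m<n$. Suppose that $|u_i-u_m|\le1$ at $(x,y)$. Since
$|u_i-u_m|\le h_m+1$ at $(0,y)$, the second inequality in \eqref{e:sheets} gives
$|x|\le2(h_m+2)/b_{m-1}$. By \eqref{e:slopes} and \eqref{e:sheets},
\[
   u_n-u_m\ge d_m-4b_m(|x|+\pi)\ge d_m/2
\]
at this point. So the set $\{u_i,u_m,u_n\}$ has diameter at least $d_m/2$ at every
point of $\cC$.

The middle one of the indices $j,k,l$ is at most $\max(j,k)$. Hence
$\{u_j,u_k,u_l\}$ has diameter at least $50\,r_{jk}$, which gives the first claim.
At a point of $U_{jk}\cap U_{jl}$, we would have both $45r_{jk}<5r_{jl}$ and
$45r_{jl}<5r_{jk}$, which is impossible.
\end{proof}

\subsection{The fixed point}

Fix $j<k$ and write $r=r_{jk}$. The graphs of $u_j$ and $u_k$ have a unique common
point with $y=0$, and it depends continuously on $v$. Translate it to the origin.
For $c_0$ small, $U_{jk}$ then lies in $\{|x|<\frac14\}$.

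Fix a cutoff $\vartheta(x)$ that equals $1$ on $[-\frac12,\frac12]$ and is supported
in $[-1,1]$. Since $b_k\le\varepsilon_j=c_0\delta_j$, the pair
\[
   \big(b_jx+\vartheta\,(u_j-b_jx),\ \vartheta\,u_k\big)
\]
belongs to $\cU(b_j,\delta_j)$ for $c_0$ small. Its set $V_{5r}$ is $U_{jk}$. Apply
Theorem \ref{t:glue} with an odd $N_{jk}\ge20\,C_j/r$, to be fixed below, and
translate back. Call the resulting surface $T_{jk}$. Over $U_{jk}$, it lies within
vertical distance $r/10$ of the graphs of $u_j$ and $u_k$.

Over $\{r/2<|u_j-u_k|<5r\}$, the surface $T_{jk}$ consists of the graphs of
$u_j+w_{jk}$ and $u_k+w_{kj}$, where
\[
   \cM(u_j+w_{jk})=\cM(u_j),\qquad \cM(u_k+w_{kj})=\cM(u_k).
\]
The gradients are bounded, so the interior $C^{1,\alpha}$ and Schauder estimates
\cite[Chapters 6 and 13]{GT} bound these graphs in $C^{11,1/2}$ on smaller sets.
Each $w$ then solves a homogeneous linear elliptic equation in divergence form, with
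coefficients bounded in $C^{10,1/2}$. A second application of the Schauder
estimates, together with (T2), gives
\begin{equation}\label{e:w}
  \|w_{jk}\|_{11}+\|w_{kj}\|_{11}\le C_{jk}/N_{jk}
  \qquad\text{on }\{r<|u_j-u_k|<4r\},
\end{equation}
where $C_{jk}$ does not depend on $v\in\cK$ or on $N_{jk}$.

Fix a smooth $\eta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,2]$ and $0$ on
$[3,\infty)$. For every ordered pair $j\ne k$, put
$\eta_{jk}=\eta(|u_j-u_k|/r_{jk})$ and
\[
  f_{jk}=\cM(u_j)-\cM(u_j+\eta_{jk}w_{jk})
  \qquad\text{on }\{r_{jk}<|u_j-u_k|<4r_{jk}\}.
\]
This vanishes unless $2r_{jk}\le|u_j-u_k|\le3r_{jk}$, and we extend it by zero. Its
support lies over an $x$-interval of length one. By \eqref{e:w}, we can fix the
integers $N_{jk}$ so that, for all $v\in\cK$ and all $j\ne k$,
\[
   \|f_{jk}\|_9\le c_0\,2^{-k}\varepsilon_j,\qquad
   |\nabla(\eta_{jk}w_{jk})|\le\tfrac12 ,
\]
the second bound being on the set in \eqref{e:w}.

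\begin{Lem}\label{l:fixed}
There is $v\in\cK$ such that $\cM(u_j)=\sum_{k\ne j}f_{jk}$ for every $j$.
\end{Lem}

\begin{proof}
Write $\cM(u_j)=\Delta v_j+\dv Q_j$, where
\[
  Q_j=\frac{\nabla u_j}{\sqrt{1+|\nabla u_j|^2}}
       -\frac{(b_j,0)}{\sqrt{1+b_j^2}}-\nabla v_j .
\]
Then $\|Q_j\|_{10}\le Cb_j\varepsilon_j$, with $C$ absolute. Let $v_j^*$ be the
solution of
\[
   \Delta v_j^*=-\dv Q_j+\sum_{k\ne j}f_{jk}
\]
given by Lemma \ref{l:flat} with $\kappa=0$ and $m=9$. It is even in $y$, it has
mean zero on $\{x=0\}$, and
\[
   \|\nabla v_j^*\|_{10}\le C(b_j+c_0)\,\varepsilon_j\le\varepsilon_j
\]
for $c_0$ small. So $v\mapsto v^*$ maps $\cK$ to itself.

This map is continuous. Indeed, by (T2), \eqref{e:w} and interpolation, each $Q_j$
and each $f_{jk}$ depends continuously on $v$ for locally uniform convergence. The
sum over $k$ converges uniformly. Finally, the solution operator of Lemma
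\ref{l:flat} preserves locally uniform convergence of bounded data, since it
integrates the zero mode from $x=0$ and has an exponentially decaying kernel on the
other modes. The Schauder--Tychonoff theorem now gives a fixed point.
\end{proof}

\subsection{The embedded surface}

Fix $v$ as in Lemma \ref{l:fixed}. Start with the union of the graphs of the $u_j$.
For each $j<k$, change the graphs of $u_j$ and $u_k$ over $U_{jk}$ as follows:
\begin{itemize}
\item Over $\{|u_j-u_k|<2r_{jk}\}$, replace them by $T_{jk}$.
\item Over $\{r_{jk}<|u_j-u_k|<4r_{jk}\}$, replace them by the graphs of
$u_j+\eta_{jk}w_{jk}$ and $u_k+\eta_{kj}w_{kj}$.
\end{itemize}
These two prescriptions agree on the overlap, and nothing changes where
$|u_j-u_k|\ge3r_{jk}$. By Lemma \ref{l:separate}, different changes to the same
graph take place over disjoint sets. Let $\Sigma$ be the result.

The surface $\Sigma$ is {\bf minimal}. On $U_{jk}$ we have $\cM(u_j)=f_{jk}$ and
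$\cM(u_k)=f_{kj}$. Both vanish where $|u_j-u_k|<2r_{jk}$, so $T_{jk}$ is minimal
there by (T1). On the transition region,
\[
   \cM(u_j+\eta_{jk}w_{jk})=\cM(u_j)-f_{jk}=0,
\]
and likewise for $u_k$. On the rest of the $j$-th graph, all the $f_{jk}$ vanish, so
$\cM(u_j)=0$.

It is {\bf proper}. By \eqref{e:sheets}, any ball meets only finitely many of the
graphs. The piece inserted for $j<k$ lies within distance one of the graph of $u_k$.
So any ball meets only finitely many of these pieces as well.

It is {\bf embedded}. Fix a point of $\cC$. By Lemma \ref{l:separate}, the indices
split into disjoint pairs $\{j,k\}$ for which the point is in $U_{jk}$, and single
indices. A single index $l$ contributes the height $u_l$, and these heights are
distinct. A pair contributes heights within $r_{jk}/10$ of $u_j$ or $u_k$. By Lemma
\ref{l:separate}, these differ from all heights contributed by other indices or
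pairs. The piece belonging to one pair is itself embedded, because $T_{jk}$ is
embedded and the two transition graphs are at least $4r_{jk}/5$ apart.

It is {\bf connected}. The part of $T_{jk}$ over $\{|u_j-u_k|\le2r_{jk}\}$ is
connected, since $T_{jk}$ retracts onto it along its four graphical wings. The
strips $U_{jk}$, with $j$ fixed, are disjoint and locally finite. So the remaining
parts of the $j$-th graph and the pieces inserted into it form a connected chain.
The chains for $j$ and $k$ share a piece of $T_{jk}$.

\subsection{Prescribed area growth}

We write $a_+=\max(a,0)$.

\begin{Thm}\label{t:main}
Let $0<h_1<h_2<\cdots$ tend to infinity, and let $\varepsilon>0$. There is a
connected, properly embedded, singly periodic minimal surface $\Sigma\subset\RR^3$
such that
\[
  \Big|\Area\,(B_R\cap\Sigma)-\pi\sum_{j=1}^\infty(R^2-h_j^2)_+\Big|
     \le\varepsilon R^2\qquad\text{for all }R\ge1 .
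\]
\end{Thm}

\begin{proof}
We may assume that $\varepsilon<1$ and take the surface constructed above. In this
proof, $C$ denotes absolute constants.

Where $|x|\le R$, we have $|u_j-h_j|\le9b_jR$ by \eqref{e:sheets}. So the projection
of the part of the $j$-th graph in $B_R$ lies between the two centered disks with
squared radii
\[
   \big(R^2-(h_j\pm9b_jR)_+^2\big)_+ .
\]
The function $h\mapsto(R^2-h_+^2)_+$ is $2R$-Lipschitz, and the area element of the
graph is between $1$ and $1+2b_j^2$. Hence the area of this graph in $B_R$ differs
from $\pi(R^2-h_j^2)_+$ by at most $Cb_jR^2$. The sum of these errors is at most
$Cc_0\varepsilon R^2$.

For $j<k$, the set $U_{jk}\subset\cC$ has area at most $Cr_{jk}/b_j\le CC_jr_{jk}$.
By this and (T3), the pieces removed and inserted over $U_{jk}$ have area at most
\[
   CC_jr_{jk}\le Cc_0\,\varepsilon\,2^{-j-k}
\]
per period. The ball $B_R$ meets at most $CR$ periods. So all the changes together
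alter the area by at most $Cc_0\varepsilon R$. Taking $c_0$ small completes the
proof.
\end{proof}

\begin{Cor}\label{c:main}
\begin{enumerate}
\item[(a)] Let $\Phi:[0,\infty)\to\RR$ be convex with $\Phi(t)/t\to\infty$. There is
a connected, properly embedded minimal surface $\Sigma\subset\RR^3$ with
\[
   \Area\,(B_R\cap\Sigma)=\Phi(R^2)+O(R^2)\qquad\text{as }R\to\infty .
\]
\item[(b)] Let $\Theta:[0,\infty)\to(0,\infty)$ be nondecreasing and unbounded, and
let $\lambda>1$. There is a connected, properly embedded minimal surface
$\Sigma\subset\RR^3$ such that, for all large $R$,
\[
  \Theta(R)\le\frac{\Area\,(B_R\cap\Sigma)}{\pi R^2}
     \le\frac{3}{1-\lambda^{-2}}\,\Theta(\lambda R).
\]
In particular, the area can grow faster than any given increasing function.
\end{enumerate}
\end{Cor}

\begin{proof}
(a) Let $\Phi'$ be the right derivative, and put
$t_j=\inf\{t\ge1:\Phi'(t)\ge\pi j\}$. This sequence is nondecreasing and tends to
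infinity. For $t\ge1$, we have $\pi\,\#\{j:t_j\le t\}=\Phi'(t)+O(1)$. Integration
gives
\[
   \pi\sum_j(t-t_j)_+=\Phi(t)+O(t).
\]
The numbers $h_j=(t_j-2^{-j})^{1/2}$ are positive and strictly increasing. Replacing
$t_j$ by $h_j^2$ changes the left side by at most $\pi$. Now apply Theorem
\ref{t:main}.

(b) Apply (a) to the convex function
\[
   \Phi(t)=\frac{2\pi}{1-\lambda^{-2}}\int_0^t\Theta(\lambda\sqrt{t'})\,dt' .
\]
Keeping only the range $t'\ge R^2/\lambda^2$ for the lower bound, we get
\[
  2\,\Theta(R)\le\frac{\Phi(R^2)}{\pi R^2}
    \le\frac{2}{1-\lambda^{-2}}\,\Theta(\lambda R).
\]
The error $O(R^2)$ is absorbed for large $R$, since $\Theta\to\infty$.
\end{proof}

\begin{Rem}[All growth types]
Say that $f$ and $g$ have the same growth type if $f(R)\le Cg(CR)$ and
$g(R)\le Cf(CR)$ for some $C$ and all large $R$. By the monotonicity formula, the
area of a proper minimal surface in $B_R$ is $R^2\,\Theta(R)$ with $\Theta$
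nondecreasing. Conversely, every such function with $\Theta>0$ has the growth type
of a connected, properly embedded minimal surface in $\RR^3$. If $\Theta$ is
bounded, take the plane, and otherwise use (b).

The volume of $\Sigma\times\RR^{n-2}$ in $B_R$ has the growth type of
$R^{n-2}\Area\,(B_R\cap\Sigma)$. So the same classification, with $R^n\,\Theta(R)$,
holds for connected, properly embedded minimal submanifolds of every dimension
$n\ge2$ and every positive codimension.
\end{Rem}

\section{Final comments and further questions}

Embeddedness and connectedness put no upper bound on the area growth of a proper
minimal surface in $\RR^3$. When the growth is faster than cubic, the surface must
have infinite genus and unbounded curvature, by \cite{MPR,MR}. Thus neither of these
features of our examples can be removed. This also addresses part of the third
question in \cite{CMM}: rapid growth is compatible with embeddedness, but not with
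embeddedness and a curvature bound together.

The examples can be confined on one side. If $b_1$ and the $r_{jk}$ are taken
smaller, then \eqref{e:sheets} shows that $\Sigma\subset\{z>-\varepsilon|x|\}$. The
half-space theorem \cite{HM} rules out $\varepsilon=0$. By \cite{CM2}, confinement
on both sides, to a narrow cone around a plane, forces polynomial growth.

Corollary \ref{c:main} determines the possible growth types completely. It gives
exact asymptotics only for functions that are asymptotic to a convex function of
$R^2$, because the area of a union of planes is convex in $R^2$. We have not settled
the following finer question.

\begin{Que}
Let $\Theta$ be continuous, nondecreasing and unbounded. Is there a connected,
properly embedded minimal surface in $\RR^3$ whose area in $B_R$ is asymptotic to
$\pi R^2\,\Theta(R)$?
\end{Que}

Our surfaces also have many handles on each sheet, and Theorem \ref{t:glue} gives no
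lower bound on how many are really needed.

\begin{Que}
For a connected, properly embedded minimal surface in $\RR^3$ with faster than cubic
area growth, how fast must the genus of $B_R\cap\Sigma$ grow in terms of the area?
\end{Que}

\end{document}
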